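\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cY{\mathcal{Y}}

\begin{document}

\title[Ergodicity of filters for diffusion processes]
{Ergodicity of filters for partially observable diffusion
processes with correlated, signal dependent, or no observation noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G35, 60J60, 60H15, 93E11}

\begin{abstract}
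We solve the problem of Blackwell and Kunita on stability and unique
ergodicity of the nonlinear filter for an elliptic ergodic diffusion with
smooth diffusion matrix observed through an arbitrary smooth function. The
filter asymptotically remembers exactly one of $N$ equally likely
alternatives, where $N$ is a finite integer, which we characterize. Both
properties hold if and only if $N=1$. For the usual model with correlated
noises and locally Lipschitz coefficients $N=1$, and geometric ergodicity of
the process implies exponential stability. The proofs rest on local filtering
equations written in divergence form.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A filter is started from a guess about the initial distribution and is then
run for a long time. It is therefore important to know whether the guess is
eventually forgotten. We study this question in the following setting.

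Let $M$ be a connected smooth manifold of dimension $d_1$ without boundary,
for instance, a Euclidean space or a torus. Let $z_t$ be an ergodic diffusion
process on $M$ whose generator in local coordinates is
\begin{equation}\label{1.1}
L=a^{ij}(z)D_iD_j+b^i(z)D_i,
\end{equation}
with summation over repeated indices. We write $P^\mu$ for its law when $z_0$
has distribution $\mu$. Only $h(z_t)$ is observed, where $h$ is a given
function, and the filter is
$$
\pi^\mu_t=P^\mu\big(z_t\in\cdot\mid h(z_s),\,s\le t\big).
$$
This covers systems
\begin{equation}\label{1.2}
\begin{split}
dx_t&=b(x_t,y_t)\,dt+\theta(x_t,y_t)\,dw_t,\\
dy_t&=B(x_t,y_t)\,dt+\Theta(x_t,y_t)\,dw_t
\end{split}
\end{equation}
with observable $y_t$, in which the two noises may be correlated and $\Theta$
may depend on $x$. It also covers observations of a function of the signal
with no noise at all.

Let $\|\cdot\|$ be the total variation norm, so that mutually singular
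probability measures are at distance $2$. The filter is called {\em stable\/}
if
$$
\lim_{t\to\infty}E^\mu\|\pi^\mu_t-\pi^\nu_t\|=0
$$
whenever the law of the observation under $P^\mu$ is absolutely continuous
with respect to its law under $P^\nu$, in particular, whenever $\mu\ll\nu$.
It is called {\em uniquely ergodic\/} if the measure-valued Markov process
$\pi_t^\mu$ has exactly one invariant distribution. The problem is to decide
when the ergodicity of $z_t$ implies these properties.

The problem goes back to Blackwell \cite{Bl}, who considered finite Markov
chains and conjectured unique ergodicity. Kaijser \cite{Ka} found a
counterexample. For observations corrupted by an independent white noise a
positive answer was stated by Kunita \cite{Ku}. His proof interchanges an
intersection and a supremum of $\sigma$-fields, and it was later understood
that this step carries the whole difficulty (see \cite{Bu}, \cite{BCL}).

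The gap was closed by van Handel \cite{vH} for signals ergodic in total
variation and nondegenerate observations. Tong and van Handel \cite{TH}
extended this to two-component Markov chains whose transition kernel is
equivalent to a product of kernels. Without any nondegeneracy, a necessary and
sufficient condition was found by Chigansky and van Handel \cite{CH} for
countable state spaces. Exponential rates were obtained in \cite{AZ} for
compact state spaces and in \cite{KV}, \cite{DFMP} under local mixing
conditions and conditions on the observations. For recent results on linear
models see \cite{NP}.

These results leave \eqref{1.2} open. If the noises are correlated, the joint
law of the two paths is singular with respect to the product of their laws
(cf.\ \cite{SGH}), so the usual change of measure does not provide the
required nondegeneracy. If $\Theta$ depends on $x$, or there is no observation
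noise, the nondegeneracy is actually false, and the filter lives on moving
submanifolds. Filtering equations for such models were derived under
structural assumptions in \cite{JL} and \cite{CKX}. We know of no general
result on their long time behavior.

Here we solve the problem for elliptic $L$ with smooth $a$ and arbitrary
smooth $h$. If $\Theta$ in \eqref{1.2} is independent of $x$, locally
Lipschitz coefficients suffice. It turns out that the conclusion of Kunita's
theorem can fail only by a finite ambiguity. The mean distance between the
filter that knows $z_0$ and the one that does not tends to $2-2/N$, where $N$
is an integer. We characterize $N$ and bound it by the number of connected
components of explicitly described submanifolds. When these are connected, as
in the usual model with correlated noises, we also show that geometric
ergodicity is inherited by the filter. This needs no growth condition on $B$,
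and we have not seen it in such generality even for independent noises. We
obtain no rate when the submanifolds are disconnected.

Our starting point is the idea of Krylov \cite{Kr} of writing the filtering
equation in divergence form, which makes Lipschitz coefficients sufficient for
constructing the filtering density. In suitable local coordinates our problem
has the form considered there. The energy estimate for the divergence form
equation and a coupling of the type used in \cite{Wa} then show that the
filter has a positive density on the submanifolds. The rest uses only this
fact and stationarity.

Several other ideas are borrowed. Extracting information from quadratic
variations is used in \cite{JL}, \cite{CKX}. The two extreme stationary
filters of Section \ref{sec4} come from \cite{Ku}, and Lemma \ref{lem4.2} is a
stationary form of the decrease of relative entropy in \cite{COC}. The number
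$N$ is similar to the class degree of symbolic dynamics \cite{AQ}. Section
\ref{sec5} combines the splitting of \cite{Nu} with a doubling of the signal
as in \cite{KV}.

Section \ref{sec2} contains the assumptions, the statements, and some
examples. The density is constructed in Section \ref{sec3}, the number $N$ is
studied in Section \ref{sec4}, and the rate is obtained in Section \ref{sec5}.
The known facts on which we rely are gathered in Section \ref{sec6}.

\section{Main results}\label{sec2}

The following two assumptions are in force throughout.

\begin{assumption}\label{as1}
In each chart $a$ and $b$ are locally Lipschitz and $a$ is symmetric and
positive definite. The process $z_t$ does not explode and has an invariant
probability measure $m$.
\end{assumption}

\begin{remark}\label{rem2.1}
It is classical (see \cite{Kh}, \cite{BKRS}) that then $m$ and the transition
probabilities $P_t(z,\cdot)$, $t>0$, are equivalent to the volume measure,
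that $m$ is the only invariant distribution, and that the stationary process
is mixing.
\end{remark}

\begin{assumption}\label{as2}
One of the following holds.

(a) $M=M'\times M''$ with $\dim M''\ge1$, $h$ is the projection on $M''$, and
the block of $a$ corresponding to $M''$ does not depend on the point of $M'$.

(b) $h:M\to\bR^k$ is not constant, and $a$ and $h$ are infinitely
differentiable.
\end{assumption}

In case (a) set $H=h$, $M_0=M$, and $r=\dim M''$. In case (b) the observer
sees more than $h(z_t)$. Put $\Gamma(f,g)=2a^{ij}D_ifD_jg$ and let $\cA$ be
the smallest set of functions that contains the components of $h$ and is
closed under $\Gamma$. This set is countable. Define $H=(f)_{f\in\cA}$, let
$r$ be the maximum over $z$ of the dimension of the span of
$\{df(z):f\in\cA\}$, and let $M_0$ be the set where the maximum is attained.

In both cases put $d=d_1-r$ and $\eta_t=H(z_t)$. The level sets of $H$ are
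called {\em fibers}. By a {\em box\/} we mean an open set $U\subset M_0$ with
smooth coordinates $(x,y)$, defined near $\bar U$, such that

(i) $U=X\times Y$, where $X\subset\bR^d$ and $Y\subset\bR^r$ are open balls;

(ii) two points of $\bar U$ are in the same fiber if and only if they have the
same $y$, so that $H=\Phi(y)$ in $\bar U$ with a continuous one-to-one $\Phi$;

(iii) the block $a_{yy}$ of $a$ is independent of $x$ in $\bar U$.

The sets $X\times\{y\}$ are called {\em plaques}.

\begin{lemma}\label{lem2.2}
For any $\mu$ and $t>0$ the processes $h(z_s)$ and $\eta_s$, $s\le t$,
generate the same $P^\mu$-complete $\sigma$-field. The set $M_0$ is nonempty,
open, is a union of fibers, and is covered by boxes. If $M$, $a$, and $h$ are
real analytic, then $m(M_0)=1$.
\end{lemma}

Proof. Case (a) is obvious. In case (b), $\Gamma(f,g)(z_s)$ is continuous and
is the derivative of the quadratic covariation of $f(z_s)$ and $g(z_s)$. The
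first assertion follows by induction.

Since $a$ is positive definite, $df_1,\dots,df_r$ are independent at $z$ if
and only if $\det(\Gamma(f_i,f_j)(z))\ne0$. The entries of this matrix are
components of $H$. Hence $M_0$ is an open union of fibers, and in the analytic
case its complement lies in the zero set of a nontrivial analytic function.
Near a point of $M_0$ complete $y=(f_1,\dots,f_r)$ to a system of coordinates
$(x,y)$ on a product of balls. By the maximality of $r$, each $df$, $f\in\cA$,
is a combination of the $dy^i$ there. Thus all $f\in\cA$, among them
$2a_{yy}^{ij}=\Gamma(f_i,f_j)$, depend only on $y$. This proves the lemma.
\medskip

From now on the observation is $\eta_t$. Lemma \ref{lem2.2}, applied to
$(\mu+\nu)/2$, shows that equality or absolute continuity of the laws of the
observation under $P^\mu$ and $P^\nu$ is not affected by this convention. The
fibers lying in $M_0$ are $d$-dimensional manifolds. Their connected
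components, of which there are at most countably many, are called
{\em leaves}.

\begin{theorem}\label{thm1}
For any $\mu$ and $t>0$, $P^\mu$-almost surely on the event $\{z_t\in M_0\}$,
the measure $\pi_t^\mu$ is equivalent to the $d$-dimensional volume on a union
of leaves of the fiber through $z_t$.
\end{theorem}

We say that probability measures $\mu_1,\dots,\mu_k$ form a {\em hidden
family\/} if the observation has the same law under all $P^{\mu_i}$ and, for
$t=1,2,\dots$, the measures $\pi_t^{\mu_i}$ are almost surely pairwise
singular. We write $\pi^z_t$ for the filter started from the unit mass at $z$.
The next theorem is the central one.

\begin{theorem}\label{thm2}
The number of elements of a hidden family is bounded. Let $N$ be its largest
value. Then

(i) $\lim_{t\to\infty}E^m\|\pi_t^{z_0}-\pi^m_t\|=2-2/N$;

(ii) the filter is stable if and only if $N=1$;

(iii) the filter is uniquely ergodic if and only if $N=1$.
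\end{theorem}

The number $N$ can be estimated by looking at single fibers. For $z\in M_0$
let $N(z)$ be the supremum of the number of probability measures that give the
same law to the observation and are carried by pairwise disjoint unions of
leaves of the fiber through $z$. Clearly $N(z)$ does not exceed the number of
these leaves.

\begin{theorem}\label{thm3}
We have $N\le N(z)$ for almost all $z\in M_0$. If $M$ is compact and $M_0=M$,
then $N=\max_zN(z)$.
\end{theorem}

Call $z_t$ {\em geometrically ergodic\/} if
$\|P_t(z,\cdot)-m\|\le V(z)e^{-ct}$ for a finite function $V$ and a constant
$c>0$. This is always so if $M$ is compact.

\begin{theorem}\label{thm4}
Suppose that the fibers through the points of a subset of $M_0$ of positive
measure are connected. Then $N=1$. If, in addition, $z_t$ is geometrically
ergodic, then there are $K,c>0$ such that for all $t>0$
\begin{equation}\label{2.1}
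E^m\|\pi^{z_0}_t-\pi^m_t\|\le Ke^{-ct},
\end{equation}
and $E^\mu\|\pi^\mu_t-\pi^m_t\|\le K_1Ke^{-ct}$ whenever $\mu\le K_1m$.
\end{theorem}

In case (a) all fibers are connected. In particular, Kunita's theorem holds
for correlated noises.

\begin{corollary}\label{cor}
Consider \eqref{1.2} in $\bR^d\times\bR^r$ with $y_0=0$, constant $\Theta$,
and locally Lipschitz $b,B,\theta$ depending only on $x$. Assume that the rows
of $\theta(x)$ and $\Theta$ together are linearly independent for each $x$,
and that $x_t$ does not explode and has an invariant distribution $m'$. Then
the filter of $x_t$ given $y_s$, $s\le t$, is stable and uniquely ergodic.
Suppose also that the generator $L'$ of $x_t$ satisfies $L'V\le K'-c'V$ for
some $K',c'>0$ and a $C^2$ function $V\ge1$ tending to infinity at infinity.
Then the estimates of Theorem \ref{thm4} hold with $x_0,m'$ in place of
$z_0,m$.
\end{corollary}

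Indeed, consider $y_t$ modulo $\mathbb Z^r$ and start it from an independent
uniformly distributed point. We obtain case (a) on $\bR^d\times\bT^r$ with $m$
the product of $m'$ and the uniform distribution. The filter of $(x_t,y_t)$ is
the product of the original filter and the unit mass at $y_t$, which is
uniform and independent of the original filter. The condition on $V$ implies
geometric ergodicity of $(x_t,y_t)$ by \cite{MT}.

\begin{remark}
Every value of $N$ occurs, even with nondegenerate observation noise. On
$(\bR/2\pi\mathbb Z)^3$ take
$$
dx_t=dw^0_t,\quad dy^1_t=(2+\cos Nx_t)\,dw^1_t,\quad
dy^2_t=(2+\sin Nx_t)\,dw^2_t
$$
and observe $y_t$. Then $\pi^{z_0}_t$ is a unit mass and $\pi^m_t$ is uniform
on $N$ points. On the other hand, for Brownian motion on the circle and
$h(z)=\cos z$ we have $N(z)=2$ on $M_0$ but $N=1$, since the sign of
$\sin z_t$ is forgotten at its first zero. So the condition $M_0=M$ in Theorem
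\ref{thm3} cannot be dropped.
\end{remark}

\begin{remark}
Ellipticity cannot be replaced with H\"ormander's condition. If
$dz^1_t=dw_t$, $dz^2_t=\cos z^1_t\,dt$ on the torus and $z^1_t$ is observed,
then any number of unit masses at distinct points $(0,z^2)$ form a hidden
family.
\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

Cover $M_0$ by boxes $U_1,U_2,\dots$ and set
$\lambda(e,\cdot)=\sum_k2^{-k}\lambda_k(e,\cdot)$, where $\lambda_k(e,\cdot)$
is the normalized Lebesgue measure on the plaque $U_k\cap\{H=e\}$, and is zero
if this set is empty. Then $\lambda$ is a measurable kernel, and
$\lambda(e,\cdot)$ is equivalent to the volume on $M_0\cap\{H=e\}$. If $d=0$,
the leaves are points and the theorem is trivial, so let $d\ge1$.

Fix a box $U=X\times Y$. Extend the coefficients of $L$ from $\bar U$ to
$\bR^d\times\bR^r$ by composing them with the nearest point projection on
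$\bar X\times\bar Y$. They become bounded and Lipschitz, $a$ is uniformly
positive, and $a_{yy}$ is still independent of $x$. Let $R_z$ be the law of
the corresponding diffusion started at $z$. It coincides with $P^z$ on the set
of paths staying in $U$. Introduce the bounded Lipschitz functions
$$
\Theta=(2a_{yy})^{1/2},\quad\sigma=2a_{xy}\Theta^{-1},\quad
\gamma=(2a_{xx}-\sigma\sigma^*)^{1/2},\quad
\hat b=b_x-\sigma\Theta^{-1}b_y .
$$
Both $\Theta$ and $\gamma$ are uniformly positive. Let $Q_z$ be the law of the
solution of
\begin{equation}\label{3.1}
\begin{split}
dx_t&=\hat b(x_t,y_t)\,dt+\sigma(x_t,y_t)\,dW_t+\gamma(x_t,y_t)\,dW'_t,\\
dy_t&=\Theta(y_t)\,dW_t
\end{split}
\end{equation}
started at $z$, where $W$ and $W'$ are independent Wiener processes. By
Girsanov's theorem, on the paths defined on $[0,\delta]$, $\delta\le1$,
\begin{equation}\label{3.2}
R_z\sim Q_z,\quad\|R_z-Q_z\|\le K\sqrt\delta .
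\end{equation}

Also fix a smaller concentric box $U'=X'\times Y'$ with $\bar U'\subset U$ and
a probability density $\varphi\in C_0^\infty(X')$. In this section the
constants $K$ depend only on $L,U,U'$, and $\varphi$. We need three lemmas.

\begin{lemma}\label{lem3.1}
In \eqref{3.1} let $y_0$ be nonrandom and let $x_0$ have density $\varphi$ and
be independent of $(W,W')$. Then the conditional distribution of $x_t$ given
$y_s$, $s\le t$, has a density $p_t$, and
$$
E\|p_t-\varphi\|^2_{L_2(\bR^d)}\le Kt,\quad t\le1 .
$$
\end{lemma}

Proof. By Theorem \ref{thmA} the density exists and satisfies the divergence
form equation \eqref{6.1}. Put $u_t=p_t-\varphi$. It\^o's formula for the
square of the $L_2$ norm (see \cite{KR}) yields
\begin{multline*}
E\|u_t\|_{L_2}^2=E\int_0^t\!\int_{\bR^d}\Big[
-2\big(a_{xx}^{ij}D_ip_s+(D_ia_{xx}^{ij}-\hat b^j)p_s\big)D_ju_s\\
+\sum_k|\sigma^{ik}D_ip_s+p_sD_i\sigma^{ik}|^2\Big]\,dx\,ds .
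\end{multline*}
Substitute $p_s=u_s+\varphi$. The terms quadratic in $Du_s$ add up to
$-|\gamma Du_s|^2$. Since $\sigma$ and $a_{xx}$ are Lipschitz, the other terms
are at most $K(|Du_s|+\psi_s)\psi_s$, where
$\psi_s=|u_s|+|\varphi|+|D\varphi|$. Hence the integrand is at most
$K\psi_s^2$, and Gronwall's inequality proves the lemma.

\begin{lemma}\label{lem3.2}
Let $\delta\le1$, and let $(x_t,y_t)$ solve \eqref{3.1} with nonrandom $y_0$
and bounded $x_0$ independent of $(W,W')$. For any $x_0'\in\bR^d$ there is a
continuous process $x'_t$, $t\le\delta$, such that $x'_\delta=x_\delta$, the
law of $(x',y)$ is absolutely continuous with respect to $Q_{(x_0',y_0)}$, and
\begin{equation}\label{3.3}
E\sup_{t\le\delta}|x'_t-(1-t/\delta)x_0'-(t/\delta)x_0|^2
\le K\delta(1+E|x'_0-x_0|^2).
\end{equation}
\end{lemma}

Proof. For $f=\hat b,\sigma,\gamma$ and $t<\delta$ put
$$
f_t[\rho]=(1-t/\delta)^{-1}
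\big(f(x_t+(1-t/\delta)\rho,y_t)-f(x_t,y_t)\big).
$$
These functions vanish at $\rho=0$ and are Lipschitz in $\rho$ with constant
$K$. Therefore the equation
$$
d\rho_t=\hat b_t[\rho_t]\,dt+\sigma_t[\rho_t]\,dW_t+\gamma_t[\rho_t]\,dW'_t,
\quad\rho_0=x_0'-x_0,
$$
has a continuous solution on $[0,\delta]$, and
$E\sup_{t\le\delta}|\rho_t-\rho_0|^2\le K\delta E|\rho_0|^2$. Set
$x_t'=x_t+(1-t/\delta)\rho_t$. Then $x'_\delta=x_\delta$ and \eqref{3.3}
holds. Moreover, $(x',y)$ solves \eqref{3.1} with $W'_t$ replaced by
$$
W'_t-\delta^{-1}\int_0^t\gamma^{-1}(x'_s,y_s)\rho_s\,ds .
$$
Stop this integral when $|\rho_s|$ first reaches $n$. By Girsanov's theorem
and pathwise uniqueness, on the event $\{\sup_{t\le\delta}|\rho_t|<n\}$ the
pair $(x',y)$ coincides with a process whose law under an equivalent measure
is $Q_{(x_0',y_0)}$. We let $n\to\infty$, and this proves the lemma.

\begin{lemma}\label{lem3.3}
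Let $\delta\le1$ and let $A$ be a Borel subset of
$C([0,\delta],\bR^r)\times\bR^d$ with sections $A_y\subset\bR^d$.

(i) If all $A_y$ have Lebesgue measure zero, then $Q_z(x_\delta\in A_y)=0$ for
all $z$.

(ii) If $z\in U'$ and
$Q_z(x_\delta\in A_y,\ (x_t,y_t)\in U\text{ for all }t\le\delta)=0$, then
$$
E^{Q_z}\int_{A_y}\varphi(x)\,dx\le K\sqrt\delta .
$$
\end{lemma}

Proof. (i) Fix $y_0$. By Lemma \ref{lem3.1},
$$
\int\varphi(x')\,Q_{(x',y_0)}(x_\delta\in A_y)\,dx'
=E\int_{A_y}p_\delta\,dx=0 .
$$
Thus $Q_{(x_0',y_0)}(x_\delta\in A_y)=0$ for some $x_0'$. By Lemma
\ref{lem3.2} the same holds for every other starting point $x_0$.

(ii) Write $z=(x_0',y_0)$ and use Lemma \ref{lem3.2} with $x_0$ having density
$\varphi$. Almost surely, $x_\delta\in A_y$ can happen only if $(x',y)$ leaves
$U$. The segment joining $x_0'$ and $x_0$ lies in $X'$, and
$E\sup_{t\le\delta}|y_t-y_0|^2\le K\delta$. By \eqref{3.3} and Chebyshev's
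inequality, $P(x_\delta\in A_y)\le K\delta$. Hence, by Lemma \ref{lem3.1},
$$
E\int_{A_y}\varphi\,dx\le E\int_{A_y}p_\delta\,dx
+E\int_{X'}|p_\delta-\varphi|\,dx\le K\sqrt\delta .
$$
The law of $y$ does not depend on $x_0$, so this proves the lemma.
\medskip

{\bf Proof of Theorem \ref{thm1}}. Let $Z_\eta\subset M_0$ be a set depending
in a jointly measurable way on the path $\eta_s$, $s\le t$. For
$\delta<t\wedge1$ let $\Omega_\delta$ be the event that $z_s\in U$ for all
$s\in[t-\delta,t]$. Fix the path of $z$ on $[0,t-\delta]$, with
$z_{t-\delta}\in U$. For $y\in C([0,\delta],Y)$ starting from the
$y$-coordinate of $z_{t-\delta}$, let $\eta^y$ be the path $\eta$ on
$[0,t-\delta]$ continued by $\Phi(y)$, and put
$$
A_y=\{x\in X:(x,y_\delta)\in Z_{\eta^y}\}.
$$
For other $y$ put $A_y=\emptyset$. By the Markov property, the conditional
probability of $\{z_t\in Z_\eta\}\cap\Omega_\delta$ is
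\begin{equation}\label{3.4}
R_{z_{t-\delta}}\big(x_\delta\in A_y,\ (x_s,y_s)\in U
\text{ for all }s\le\delta\big).
\end{equation}

First let $Z_\eta$ be a set of $\lambda(\eta_t,\cdot)$-measure zero that
carries the part of $\pi^\mu_t|_{M_0}$ singular with respect to
$\lambda(\eta_t,\cdot)$. Then all $A_y$ are null sets, and \eqref{3.4}
vanishes by \eqref{3.2} and Lemma \ref{lem3.3} (i). Letting $\delta\to0$ and
using all the boxes $U_k$, we get $E^\mu\pi_t^\mu(Z_\eta)=0$. Since
$\pi^\mu_t$ is carried by the fiber through $z_t$, we conclude that
$\pi^\mu_t=g_\eta\,\lambda(\eta_t,\cdot)$ on $\{z_t\in M_0\}$ for a jointly
measurable $g$.

Next let $Z_\eta=\{z\in M_0:g_\eta(z)=0\}$. Then $P^\mu(z_t\in Z_\eta)=0$, so
\eqref{3.4} again vanishes almost surely. On $\{z_t\in U\}$ define
$$
J=\int_X\varphi(x)\,I_{Z_\eta}(x,y(z_t))\,dx\le1 .
$$
On $\Omega_\delta$ this is the integral of $\varphi$ over $A_y$. By
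\eqref{3.2} and Lemma \ref{lem3.3} (ii),
$$
E^\mu JI_{\Omega_\delta}I_{z_{t-\delta}\in U'}\le K\sqrt\delta .
$$
If $z_t\in U'$, both indicators equal one for all small $\delta$. Hence $J=0$
almost surely on $\{z_t\in U'\}$. Using countably many $U'$ and $\varphi$, we
see that almost surely on $\{z_t\in U\}$ the density $g_\eta$ is positive
almost everywhere on the plaque $U\cap\{H=\eta_t\}$.

The last property depends only on $\eta$. By conditioning on $\eta$, it holds
almost surely on the event $\{\pi_t^\mu(U)>0\}$. Thus, with probability one,
each plaque $U_k\cap\{H=\eta_t\}$ either has zero mass or carries an almost
everywhere positive density. Two overlapping plaques are of the same kind, and
any two points of a leaf are joined by a chain of overlapping plaques. This
proves the theorem.

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec4}

Let $P$ be the law of the stationary process on $C(\bR,M)$ and let
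$\vartheta_s$ be the shift. Put
$$
\cF_t=\sigma(z_s,s\le t),\quad\cY_{u,t}=\sigma(\eta_s,u\le s\le t),\quad
\cY_t=\cY_{-\infty,t},\quad\cG_t=\bigcap_{u<t}(\cF_u\vee\cY_t).
$$
We consider the conditional distributions
$\kappa^u_t$, $\beta^u_t$, $\pi_t$, $\alpha_t$ of $z_t$ given
$\cY_{u,t}$, $\cF_u\vee\cY_t$, $\cY_t$, $\cG_t$, respectively. We choose them
so that $\pi_t=\pi_0\circ\vartheta_t$ and $\alpha_t=\alpha_0\circ\vartheta_t$.
In the notation of Section \ref{sec6}, Lemma \ref{lemA} (i) gives
\begin{equation}\label{4.1}
\kappa^u_t=F_{t-u}(m,\vartheta_u\eta),\quad
\beta^u_t=F_{t-u}(\delta_{z_u},\vartheta_u\eta),\quad
\pi_t=F_{t-u}(\pi_u,\vartheta_u\eta).
\end{equation}

\begin{lemma}\label{lem4.1}
We have $\alpha_0\ll\pi_0$ (a.s.),
\begin{equation}\label{4.2}
\lim_{u\to-\infty}\big(E\|\kappa^u_0-\pi_0\|+E\|\beta_0^u-\alpha_0\|\big)=0,
\end{equation}
and $\alpha_t=F_{t-s}(\alpha_s,\vartheta_s\eta)$ (a.s.) for any $s<t$.
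\end{lemma}

Proof. For an integer $v<0$ let $G_v$ be the event that $z_j\in M_0$ for some
integer $j\in(v,0)$. Since $M_0$ is an open union of fibers,
$G_v\in\cY_{v,0}$. By ergodicity $P(G_v)\to1$ as $v\to-\infty$.

On $\{z_j\in M_0\}$ Theorem \ref{thm1} gives
$\beta^v_j\ll\lambda(\eta_j,\cdot)$, and so $\beta^v_j\ll\kappa^v_j$ by Lemma
\ref{lemA} (iv). Given $\cF_v\vee\cY_j$, the process $\vartheta_jz$ has law
$P^{\beta^v_j}$. By Lemma \ref{lemA} (i) and (ii), on the same event
$$
\beta_0^v=F_{-j}(\beta^v_j,\vartheta_j\eta)\ll
F_{-j}(\kappa^v_j,\vartheta_j\eta)=\kappa_0^v .
$$
Thus $\beta_0^v=g\kappa_0^v$ on $G_v$ for some $g=g(\omega,z)$.

Consider the measure $\hat P(d\omega\,dz)=I_{G_v}P(d\omega)\kappa^v_0(dz)$,
and let $\cB$ be the Borel $\sigma$-field of $M$. If
$\cY_{v,0}\subset\cH\subset\cF_v\vee\cY_0$, then by the definition of
conditional expectation
$$
P(z_0\in dz\mid\cH)=\hat E(g\mid\cH\otimes\cB)\,\kappa_0^v(dz)
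\quad\text{on }G_v .
$$
For $\cH=\cY_{u,0}$ and for $\cH=\cF_u\vee\cY_0$, $u\le v$, these densities
form a martingale and a reverse martingale, respectively. They converge in
$L_1(\hat P)$ as $u\to-\infty$. So $\kappa^u_0$ and $\beta_0^u$ converge on
$G_v$ in the mean in total variation. The limits are $\pi_0$ and $\alpha_0$,
as is seen by applying martingale convergence to each fixed Borel set. This
yields \eqref{4.2}. Taking $\cH=\cG_0$ we get $\alpha_0\ll\kappa^v_0$ on
$G_v$, and $\alpha_0\ll\pi_0$ follows from Lemma \ref{lemA} (iv).

Finally, $\beta^u_t=F_{t-s}(\beta_s^u,\vartheta_s\eta)$ for $u<s$. Lemma
\ref{lemA} (iii), applied given $\cF_u\vee\cY_s$, shows that
$$
E\|\beta^u_t-F_{t-s}(\alpha_s,\vartheta_s\eta)\|
\le2E\|\beta^u_s-\alpha_s\| .
$$
We let $u\to-\infty$, and this proves the lemma.
\medskip

Denote by $D(\mu,\nu;z)$ a jointly Borel version of the density of the
absolutely continuous part of $\mu$ with respect to $\nu$. Put
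$S(\mu,\nu)=\{z:D(\mu,\nu;z)>0\}$ and $S_t=S(\alpha_t,\pi_t)$. The constant
$N$ in the next lemma will be identified later with that of Theorem
\ref{thm2}.

\begin{lemma}\label{lem4.2}
There is a constant $N\ge1$ such that $\alpha_0=NI_{S_0}\pi_0$ (a.s.).
Moreover, for almost every $\omega$, the measures $\mu=\alpha_0(\omega)$ and
$\nu=\pi_0(\omega)$ give the same law to the observation, and for
$t=1,2,\dots$, $P^\nu$-almost surely,
\begin{equation}\label{4.3}
\pi^\mu_t=NI_{S(\pi_t^\mu,\pi^\nu_t)}\pi^\nu_t,\quad
I_{S(\pi_t^\mu,\pi^\nu_t)}(z_t)=I_{S(\mu,\nu)}(z_0).
\end{equation}
\end{lemma}

Proof. The process $\zeta_t=D(\alpha_t,\pi_t;z_t)$ is stationary, and
$0<\zeta_t<\infty$ (a.s.) by Lemma \ref{lem4.1}. Condition on $\cG_0$ and put
$\mu=\alpha_0$, $\nu=\pi_0$, $f=d\mu/d\nu$. Then the future has law $P^\mu$,
and $\alpha_t=\pi^\mu_t$, $\pi_t=\pi^\nu_t$. Therefore
$$
E(\zeta_1/\zeta_0\mid\cG_0)
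=E^\nu I_{f(z_0)>0}D(\pi_1^\mu,\pi_1^\nu;z_1)
\le E^\nu\!\int D(\pi_1^\mu,\pi_1^\nu;z)\,\pi_1^\nu(dz)\le1 .
$$
So $\Delta=\ln\zeta_1-\ln\zeta_0$ satisfies $Ee^\Delta\le1$, and
$E\Delta^+<\infty$. Define $\Delta_n$ in the same way with both logarithms
truncated at $\pm n$. By stationarity $E\Delta_n^+=E\Delta^-_n$, and
$\Delta_n^\pm\uparrow\Delta^\pm$. Hence $E\Delta=0$ and
$E(e^\Delta-1-\Delta)\le0$, which implies $\Delta=0$ (a.s.). By the ergodicity
of $\vartheta_1$, all $\zeta_t$ are equal to a constant $N$. This means that
$d\alpha_0/d\pi_0=N$ almost everywhere with respect to $\alpha_0$, which is
the first assertion.

Again condition on $\cG_0$, and let $A=\{z_0\in S(\mu,\nu)\}$. Then
$P^\nu(A)=1/N$ and $P^\mu=P^\nu(\cdot\mid A)$. Put
$$
\phi=P^\nu(A\mid\cY_{0,t}),\quad\psi=P^\nu(A\mid\cY_{0,t},z_t).
$$
By Lemma \ref{lemA} (ii), the equality $\zeta_t=N$ says that $\psi=N\phi$ on
$A$. Hence
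$$
E^\nu\phi I_{\phi>1/N}=P^\nu(A,\ \phi>1/N)=0 .
$$
As $E^\nu\phi=1/N$, we get $\phi=1/N$ (a.s.), so the two laws of the
observation coincide. Then $\psi=1$ on $A$, and $E^\nu\psi=P^\nu(A)$ gives
$\psi=I_A$. Thus $D(\pi^\mu_t,\pi^\nu_t;z_t)=NI_A$ holds $P^\nu$-almost
surely. This implies \eqref{4.3} and proves the lemma.

\begin{lemma}\label{lem4.3}
The number $N$ is an integer. Almost surely, the conditional distribution of
$\alpha_0$ given $\cY_0$ is uniform on $N$ pairwise singular measures whose
arithmetic mean is $\pi_0$.
\end{lemma}

Proof. Let $z_s$ and $z'_s$, $s\le0$, be two copies of the process having the
same observation and conditionally independent given it. We put primes on
objects constructed from $z'$. Note that $\pi_0'=\pi_0$.

Fix an integer $u<0$. Given $\cG_u$, the observation on $[u,0]$ is distributed
as under $P^{\alpha_u}$, that is, by Lemma \ref{lem4.2}, as under $P^{\pi_u}$.
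Given $z$, the path of $z'$ on $[u,0]$ has the $P^{\pi_u}$-conditional law of
the signal given this observation. Hence, given $\cG_u$, this path has law
$P^{\pi_u}$. By \eqref{4.3},
$$
I_{S_0}(z'_0)=I_{S_u}(z'_u)\quad\text{(a.s.)}.
$$
The conditional distribution of $z_0'$ given $z$ and $z_s'$, $s\le u$, is
$(\beta_0^u)'$. It follows that $(\beta_0^u)'(S_0)\in\{0,1\}$. By \eqref{4.2},
$\alpha_0'(S_0)\in\{0,1\}$ (a.s.).

If $\alpha_0'(S_0)=0$, then $\alpha_0$ and $\alpha_0'$ are singular. If
$\alpha_0'(S_0)=1$, they are equal, because $\pi_0(S_0)=\pi_0(S'_0)=1/N$.
Therefore
$$
P(\alpha_0'=\alpha_0\mid z)=E(\alpha'_0(S_0)\mid z)=\pi_0(S_0)=1/N .
$$
Thus the conditional distribution of $\alpha_0$ is concentrated on atoms of
mass $1/N$, and distinct atoms are singular. Their mean is
$E(\alpha_0\mid\cY_0)=\pi_0$. This proves the lemma.
\medskip

{\bf Proof of Theorem \ref{thm2}}. Let $N$ be the number from Lemma
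\ref{lem4.2}. By \eqref{4.1} and \eqref{4.2},
$$
E^m\|\pi^{z_0}_t-\pi^m_t\|=E\|\beta_0^{-t}-\kappa_0^{-t}\|
\to E\|\alpha_0-\pi_0\|=2-2/N .
$$

Next, for $t>1$ put $\hat\pi_t=F_{t-1}(m,\vartheta_1\eta)$ and
$\hat\beta_t=F_{t-1}(\delta_{z_1},\vartheta_1\eta)$. We claim that for every
$\mu$
\begin{equation}\label{4.4}
\lim_{t\to\infty}E^\mu\|(\pi_t^\mu-N\hat\pi_t)^+\|=0 .
\end{equation}
Indeed, $\xi_t=\|(\hat\beta_t-N\hat\pi_t)^+\|\le1$ is a function of
$\vartheta_1z$. It tends to zero in $P^m$-probability by \eqref{4.2} and the
inequality $\alpha_0\le N\pi_0$. By Remark \ref{rem2.1} the law of
$\vartheta_1z$ under $P^\mu$ is absolutely continuous with respect to $P^m$,
so $E^\mu\xi_t\to0$. Since $\pi^\mu_t=E^\mu(\hat\beta_t\mid\cY_{0,t})$ and
$\hat\pi_t$ is $\cY_{0,t}$-measurable, Jensen's inequality yields \eqref{4.4}.

If $\mu_1,\dots,\mu_k$ is a hidden family, then by evaluating the measures
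$\pi^{\mu_i}_t$ on disjoint sets carrying them we get
$$
k\le N+\sum_i\|(\pi^{\mu_i}_t-N\hat\pi_t)^+\| .
$$
By \eqref{4.4}, $k\le N$. Conversely, for almost every past of the
observation, each of the atoms $\mu_1,\dots,\mu_N$ from Lemma \ref{lem4.3}
satisfies the conclusions of Lemma \ref{lem4.2} with $\nu=\pi_0$. They give
the same law to the observation, so $\pi_t^\nu$ is the mean of the
$\pi_t^{\mu_i}$. By \eqref{4.3} the indicators of the sets
$S(\pi_t^{\mu_i},\pi_t^\nu)$ add up to one $\pi^\nu_t$-almost everywhere.
Hence the atoms form a hidden family. This identifies $N$ and proves (i).

If $N=1$, then \eqref{4.4} says that $E^\mu\|\pi^\mu_t-\hat\pi_t\|\to0$ for
all $\mu$. Convergence in probability of functions of the observation is
preserved under an absolutely continuous change of its law, so the filter is
stable. If $N\ge2$, take a hidden family $\mu,\mu'$ and put
$\nu=(\mu+\mu')/2$. Then $\mu\ll\nu$ and $\|\pi^\mu_t-\pi^\nu_t\|=1$ for all
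integers $t\ge1$. This proves (ii).

By \eqref{4.1}, Lemma \ref{lem4.1}, and Lemma \ref{lemA} (i), the
distributions of $\pi_0$ and $\alpha_0$ are invariant for the filter. If
$N\ge2$, they differ. Indeed, $\pi_0=E(\alpha_0\mid\cY_0)\ne\alpha_0$, so
$E\alpha_0(A)^2>E\pi_0(A)^2$ for some Borel set $A$. Now let $N=1$ and let
$\Lambda$ be any invariant distribution. Its barycenter is invariant for $z_t$
and thus equals $m$. Draw $\mu$ from $\Lambda$ and then $z$ from $P^\mu$. Then
$\pi^\mu_t$ has distribution $\Lambda$, and $\hat\pi_t$ is distributed as
$\kappa_0^{1-t}$. By \eqref{4.4} and \eqref{4.2}, $\Lambda$ is the
distribution of $\pi_0$. This proves (iii) and the theorem.
\medskip

{\bf Proof of Theorem \ref{thm3}}. Since
$\alpha_0=F_1(\alpha_{-1},\vartheta_{-1}\eta)$, Theorem \ref{thm1} applies to
$\alpha_0$. Hence, almost surely on $\{z_0\in M_0\}$, each atom from Lemma
\ref{lem4.3} is equivalent to the volume on a union of leaves of the fiber
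through $z_0$. The atoms are pairwise singular, so these unions are disjoint.
They also give the same law to the observation. Thus $N\le N(z_0)$.

Now let $M=M_0$ be compact. Let $\cR$ be the set of pairs of points lying in
the same fiber and $\cR_0$ the set of pairs lying in the same leaf. We show
that $\cR_0$ is open and closed in $\cR$.

If $(z,z')\in\cR_0$, the two points are joined by a finite chain of
overlapping plaques. The plaques of the same boxes that belong to a nearby
fiber still overlap, and a fiber meets a box in at most one plaque. So $\cR_0$
is open in $\cR$. Next let $\cR_0\ni(z_n,z_n')\to(z,z')$. The leaf $C$ of $z$
is open and closed in the compact fiber $\Sigma$ of $z$. Choose an open set
$O\supset C$ with $\bar O\cap\Sigma=C$. By compactness, for large $n$ the
fiber of $z_n$ does not meet $\partial O$, so the leaf of $z_n$ lies in $O$.
Thus $z'\in\bar O\cap\Sigma=C$, and $\cR_0$ is closed.

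Let $\mu$ and $\mu'$ give the same law to the observation and be carried by
disjoint unions of leaves of one fiber. On $[0,t]$ construct $z$ and $z'$ with
laws $P^\mu$ and $P^{\mu'}$, having the same observation and conditionally
independent given it. The continuous curve $(z_s,z'_s)$ in $\cR$ starts
outside $\cR_0$ and hence stays outside. Therefore, almost surely no leaf is
charged by both $\pi^\mu_t$ and $\pi_t^{\mu'}$, and these measures are
singular. It follows that the families in the definition of $N(z)$ are hidden,
so $N(z)\le N$ for all $z$. This proves the theorem.

\section{Proof of Theorem \ref{thm4}}\label{sec5}

That $N=1$ follows from Theorem \ref{thm3}. To prove \eqref{2.1} we construct
random times at which the signal regenerates conditionally on the observation.
We keep the notation of Section \ref{sec4}.

Take a compact subset of $M_0$ of positive measure through whose points the
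fibers are connected, and let $O$ be its image under $H$. Put
$G=\{\eta_1\in O,\ \eta_2\in O\}$. By Remark \ref{rem2.1}, $q:=P(G)>0$.

\begin{lemma}\label{lem5.1}
There are a function $s\in[0,1]$ of the path of $z$ on $[0,2]$, an event
$G'\subset G$ determined by this path, and a constant $s_0>0$ such that
$P(G\setminus G')\le q/8$, $s\ge s_0$ on $G'$, and for bounded Borel $f,g$
\begin{equation}\label{5.1}
E\big(s\,f(z_0)g(z_2)\mid\cY_{0,2}\big)=\int f\,d\nu'\int g\,d\nu'',
\end{equation}
where $\nu',\nu''$ are $\cY_{0,2}$-measurable finite measures.
\end{lemma}

Proof. We argue on $G$. Let $\nu_i$ be the conditional distribution of $z_i$
given $\cY_{0,2}$, $i=0,1,2$. By Theorem \ref{thm1}, the conditional
distribution of $z_2$ given $z_1$ and $\cY_{0,2}$ is equivalent to
$\lambda(\eta_2,\cdot)$. So, given $\cY_{0,2}$, the pair $(z_1,z_2)$ has an
almost everywhere positive density $\ell_{12}$ with respect to
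$\nu_1\times\nu_2$.

In the same way, given $\cY_{0,1}$, the law of $(z_0,z_1)$ is equivalent to a
product measure. Hence the conditional distribution of $z_0$ given $z_1$ and
$\cY_{0,1}$ is equivalent to a measure not depending on $z_1$. By the Markov
property it does not change if we also condition on $\cY_{1,2}$. So, given
$\cY_{0,2}$, the pair $(z_0,z_1)$ has an almost everywhere positive density
$\ell_{01}$ with respect to $\nu_0\times\nu_1$. Since $z_0$ and $z_2$ are
independent given $z_1$ and $\cY_{0,2}$, the density of $(z_0,z_2)$ with
respect to $\nu_0\times\nu_2$ is
$$
\ell(z_0,z_2)=\int\ell_{01}(z_0,z)\ell_{12}(z,z_2)\,\nu_1(dz).
$$

For $\varepsilon>0$ set
$$
A_0=\{z:\nu_1(\ell_{01}(z,\cdot)\ge\varepsilon)\ge2/3\},\quad
A_2=\{z:\nu_1(\ell_{12}(\cdot,z)\ge\varepsilon)\ge2/3\}.
$$
Then $\ell\ge\varepsilon^2/3$ on $A_0\times A_2$. As $\varepsilon\to0$, both
$\nu_0(A_0)$ and $\nu_2(A_2)$ tend to one. Hence, for small $\varepsilon$, the
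event
$$
G'=G\cap\{z_0\in A_0,\ z_2\in A_2,\ \ell(z_0,z_2)\le1/\varepsilon\}
$$
satisfies $P(G\setminus G')\le q/8$. Put
$s=\varepsilon^2/(3\ell(z_0,z_2))$ on $G\cap\{z_0\in A_0,z_2\in A_2\}$ and
$s=0$ elsewhere. Then $s\ge\varepsilon^3/3$ on $G'$, and \eqref{5.1} holds
with $\nu'=(\varepsilon^2/3)I_GI_{A_0}\nu_0$ and $\nu''=I_GI_{A_2}\nu_2$. This
proves the lemma.
\medskip

Fix $n$ and write $\cY=\cY_{0,2n}$. Introduce $\chi_j\in\{0,1\}$,
$j=0,\dots,n-1$, which are independent given $z$ and satisfy
$P(\chi_j=1\mid z)=s\circ\vartheta_{2j}$. For fixed $j$, call the path of $z$
on $[0,2j]$ together with $\chi_0,\dots,\chi_{j-1}$ the {\em left part}, and
the path on $[2j+2,2n]$ the {\em right part}.

Given $\chi_j$ and the path on $[2j,2j+2]$, the two parts are independent, and
their conditional laws depend only on $z_{2j}$ and $z_{2j+2}$, respectively.
By \eqref{5.1} they are therefore independent given $\cY_{2j,2j+2}$ and
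$\{\chi_j=1\}$. Further conditioning on a function of the left part and a
function of the right part preserves independence. Thus the two parts are
independent given $\cY$ and $\{\chi_j=1\}$.

Let $(z',\chi')$ be a copy of $(z,\chi)$ on $[0,2n]$ having the same
observation and conditionally independent of $(z,\chi)$ given $\cY$. Let
$\tau$ be the first $j$ with $\chi_j=\chi_j'=1$, and put $\tau=\infty$ if
there is none. Given $\cY$ and $\{\chi_j=\chi'_j=1\}$, the two left parts and
the two right parts are independent, the right parts have the same law, and
the event $\{\tau=j\}$ is determined by the left parts. Hence, for any
measurable $f$ with $|f|\le1$,
$$
EI_{\tau=j}f(\eta,z_0,z_{2n})=EI_{\tau=j}f(\eta,z_0,z'_{2n}),
$$
where $\eta$ is the observation on $[0,2n]$. Given $\cY$ and $z_0$, the laws
of $z_{2n}$ and $z'_{2n}$ are $\pi^{z_0}_{2n}$ and $\pi^m_{2n}$. Summing over
$j$ and taking the supremum over $f$, we obtain
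\begin{equation}\label{5.2}
E^m\|\pi^{z_0}_{2n}-\pi^m_{2n}\|\le2P(\tau=\infty)\le2E(1-s_0^2)^{n_*},
\end{equation}
where $n_*$ is the number of $j<n$ such that both $\vartheta_{2j}z$ and
$\vartheta_{2j}z'$ belong to $G'$.

If an event $A$ is determined by the path on $[0,2]$, then
$I_A\circ\vartheta_{2j}-P^{z_{2j}}(A)$ are bounded martingale differences. By
Azuma's inequality and Theorem \ref{thmB}, the frequency of $A$ among the $n$
blocks differs from $P(A)$ by more than $q/8$ with probability at most
$Ke^{-cn}$. Apply this to $G$, which is the same event for both copies, and to
$G\setminus G'$ for each copy. Outside an event of probability at most
$3Ke^{-cn}$ we get
$$
n_*\ge(7q/8-q/4-q/4)n=3qn/8 .
$$
Together with \eqref{5.2} this gives \eqref{2.1} for $t=2n$. For
$t\in(2n,2n+2)$ the left-hand side of \eqref{2.1} is at most twice its value
at $2n$, by Lemma \ref{lemA} (i) and (iii).

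Finally, $\pi^\mu_t=E^\mu(\pi_t^{z_0}\mid\cY_{0,t})$. So, if $\mu\le K_1m$,
$$
E^\mu\|\pi^\mu_t-\pi^m_t\|\le E^\mu\|\pi_t^{z_0}-\pi^m_t\|
\le K_1E^m\|\pi_t^{z_0}-\pi^m_t\| .
$$
This proves the theorem.

\section{Appendix}\label{sec6}

The first result is the case $p=2$, $B=0$ of Lemma 2.5 and Theorems 2.6 and
2.8 (i) of \cite{Kr}.

\begin{theorem}\label{thmA}
In \eqref{3.1} let $d,r\ge1$, let the coefficients be bounded and Lipschitz,
and let $\gamma$ and $\Theta$ be symmetric and uniformly positive. Let $y_0$
be nonrandom and let $x_0$ be independent of $(W,W')$ and have a density
$\varphi\in C_0^\infty(\bR^d)$. Then the conditional distribution of $x_t$
given $y_s$, $s\le t$, has a density $p_t$ such that $p_0=\varphi$,
$E\int_0^1\|p_t\|_{W^1_2}^2\,dt<\infty$, and in the sense of distributions
\begin{multline}\label{6.1}
dp_t=D_j\big(a_{xx}^{ij}D_ip_t+(D_ia_{xx}^{ij}-\hat b^j)p_t\big)\,dt\\
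-(\sigma^{ik}D_ip_t+p_tD_i\sigma^{ik})\,dW^k_t .
\end{multline}
Here $2a_{xx}=\sigma\sigma^*+\gamma\gamma^*$, $D_i=\partial/\partial x^i$, and
the coefficients are taken at $(x,y_t)$.
\end{theorem}

Next come standard properties of conditional distributions. All spaces
involved are Polish, so conditional distributions and Lebesgue decompositions
can be chosen measurably in their parameters. In particular, there are Borel
maps $F_t(\mu,\eta)$, depending on the path $\eta$ only on $[0,t]$, such that
$\pi_t^\mu=F_t(\mu,\eta)$ $P^\mu$-almost surely for all $\mu$. This is the
version of the filter we use. Below, $P$ is the stationary law or one of the
laws $P^\nu$.

\begin{lemma}\label{lemA}
(i) Let $\cG\subset\cF_s$ and $\mu=P(z_s\in\cdot\mid\cG)$. Given $\cG$, the
process $z_{s+\cdot}$ has law $P^\mu$. In particular, for $t>s$,
$$
P(z_t\in\cdot\mid\cG\vee\cY_{s,t})=F_{t-s}(\mu,\vartheta_s\eta).
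$$

(ii) If $\mu=f\nu$, then $P^\mu$-almost surely $\pi^\mu_t\ll\pi^\nu_t$ and
$$
\frac{d\pi^\mu_t}{d\pi^\nu_t}(z_t)=
\frac{E^\nu(f(z_0)\mid\cY_{0,t},z_t)}{E^\nu(f(z_0)\mid\cY_{0,t})}.
$$

(iii) For any $\mu,\nu$ we have
$E^\mu\|\pi^\mu_t-\pi^\nu_t\|\le2\|\mu-\nu\|$.

(iv) Let $\cH\subset\cH'$ be $\sigma$-fields, $G\in\cH$, and let $\lambda$ be
an $\cH$-measurable finite random measure. If
$P(z_t\in\cdot\mid\cH')\ll\lambda$ on $G$, then
$$
P(z_t\in\cdot\mid\cH')\ll P(z_t\in\cdot\mid\cH)\ll\lambda
\quad\text{on }G .
$$
\end{lemma}

Proof. Assertion (i) is the Markov property, and (ii) is Bayes' formula. In
(iii) the laws of $(\eta,z_t)$ under $P^\mu$ and $P^\nu$ differ by at most
$\|\mu-\nu\|$, the same is true for the laws of $\eta$, and it remains to use
the triangle inequality. In (iv) the density of the middle measure is obtained
by averaging that of the first one. Its zero set is $\cH$-measurable, so on
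$G$ both measures give this set the same expected mass, which is zero. This
proves the lemma.
\medskip

The last result is a particular case of the concentration inequality of
\cite{DG}.

\begin{theorem}\label{thmB}
Let $\xi_j$ be a stationary, irreducible, aperiodic, and geometrically ergodic
Markov chain, and let $f$ be a bounded measurable function. For any
$\varepsilon>0$ there is $c>0$ such that for all $n\ge1$
$$
P\Big(\Big|\frac1n\sum_{j<n}f(\xi_j)-Ef(\xi_0)\Big|>\varepsilon\Big)
\le2e^{-cn}.
$$
\end{theorem}

\end{document}
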